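# Poisson statistics and simple eigenvalues for continuum and higher-rank Anderson models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hislop and Krishna proved that subsequential limits of the local eigenvalue counts of continuum and higher-rank Anderson models are compound Poisson in the localization region. Poisson statistics were later obtained near the spectral edges. We prove that, for the continuum alloy model and the lattice polymer model, the statistics are Poisson at every energy of the localization region, in every dimension. In the continuum no covering condition is needed. We also prove, with no localization assumption, that almost surely every eigenvalue of these operators is simple.

## 1. Results

### 1.1 The models

Let $d\ge1$ and consider on $L^2(\mathbb X)$
$$H_\omega=-\Delta+V_\omega,\qquad V_\omega=\sum_{j\in\mathbb Z^d}\omega_ju_j,\qquad u_j=u(\cdot-j).$$
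The function $u\ge0$ is bounded, compactly supported and not almost everywhere zero. The $\omega_j$ are i.i.d. with a bounded density $\rho$ supported in $[-b,b]$. Put $U=\sum_ju_j$, $v=\sqrt u$ and $v_j=\sqrt{u_j}$. We treat two cases.

**(C) Continuum.** Here $\mathbb X=\mathbb R^d$, and nothing more is assumed. After rescaling the $\omega_j$ we may take $\int u=1$.

**(D) Lattice.** Here $\mathbb X=m_1^{-1}\mathbb Z\times\dots\times m_d^{-1}\mathbb Z$ with $m_l\in\mathbb N$ and counting measure, $-\Delta\geq0$ is the nearest-neighbour graph Laplacian, and $U\equiv1$. The choice $u=1_{[0,1)^d}$ is the polymer model, with projections of rank $m_1\cdots m_d$.

A *cube* is a set $\Lambda=x+[0,L)^d$ with $x\in\mathbb Z^d$ and $L\in\mathbb N$, and $|\Lambda|=L^d$. The operator $H_\Lambda$ is the Dirichlet restriction of $H_\omega$ in case (C), and $1_\Lambda H_\omega1_\Lambda$ on $\ell^2(\Lambda)$ in case (D). Write $B_n=[-n,n)^d$ and $\chi_x=1_{x+[0,1)^d}$, and fix $r_0\in\mathbb N$ with $\operatorname{supp}u\subset B_{r_0}$. The integrated density of states $\mathcal N$ satisfies
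$$\int\phi\,d\mathcal N=\lim_{|\Lambda|\to\infty}|\Lambda|^{-1}\,\mathbb E\operatorname{tr}\phi(H_\Lambda),\qquad\phi\in C_c(\mathbb R).$$
It is locally Lipschitz by the Wegner estimate (Lemma 6).

We need localization only at the single energy $E$, in the following form.

> **(Loc)** There are positive integers $\ell_1<\ell_2<\cdots$ with $\ell_{n+1}\le\ell_n^2$ such that the following holds for every $p$ and all sufficiently large $\ell=\ell_n$. With probability at least $1-\ell^{-p}$, every $\psi\in L^2(B_\ell)$ solving $(-\Delta+V_\omega-E)\psi=0$ in the interior of $B_\ell$ satisfies $\|\chi_0\psi\|\le\ell^{-p}\|\psi\|_{L^2(B_\ell)}$.

In case (D), interior sites are those all of whose neighbours lie in the cube.

Condition (Loc) follows from the usual Green function bounds, with any boundary condition. Indeed, $\chi_0\psi=\chi_0(H_{B_\ell}-E)^{-1}[-\Delta,\vartheta]\psi$ for a cutoff $\vartheta$ that varies near the boundary. So (Loc) holds throughout the region of complete localization used in [HK], where the bootstrap multiscale analysis [GK] applies. It also follows from the fractional moment bound assumed in [DE].

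### 1.2 Main theorems

Define a point process $\xi_L$ and a measure $\nu_L$ on $\mathbb R$ by
$$\xi_L(\phi)=\operatorname{tr}\phi\big(L^d(H_{[0,L)^d}-E)\big),\qquad \nu_L(\phi)=L^d\int\phi\big(L^d(\lambda-E)\big)\,d\mathcal N(\lambda).$$

**Theorem 1 (Poisson statistics).** *In cases (C) and (D), assume (Loc) at $E$. For every compactly supported Lipschitz function $\phi\ge0$,*
$$\mathbb E\,e^{-\xi_L(\phi)}-\exp\big(-\nu_L(1-e^{-\phi})\big)\longrightarrow0\qquad(L\to\infty).$$
*The family $(\xi_L)$ is tight, and every limit point is a Poisson process with absolutely continuous intensity. If $\mathcal N$ is differentiable at $E$, then $\xi_L$ converges to the Poisson process of intensity $\mathcal N'(E)\,ds$.*

**Theorem 2 (Simplicity).** *In cases (C) and (D), almost surely every eigenvalue of $H_\omega$ is simple. No localization is assumed.*

Theorem 1 rests on the following substitute for Minami's estimate.

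**Theorem 3.** *Assume (Loc) at $E$, and let $n_Q=\operatorname{tr}1_{[E-\varepsilon,E+\varepsilon]}(H_Q)$ for a cube $Q$. If $|Q|\to\infty$ and $\varepsilon|Q|\to0$, then*
$$\mathbb E\big[n_Q1_{\{n_Q\ge2\}}\big]=o(\varepsilon|Q|).$$

### 1.3 Previous results

Poisson statistics go back to Molchanov [Mo] in one dimension and to Minami [Mi] for the rank-one lattice model. Simon [Si] proved simplicity for the latter. Klopp [Kl] treated general one-dimensional continuum models. For $d\ge2$ and higher or infinite rank, the best results known to me are the following.

* **Hislop and Krishna [HK]** show that limiting counts in the localization region are compound Poisson. The Lévy measure is supported in $\{1,\dots,\text{rank}\}$ on the lattice and in $\mathbb N$ in the continuum.
* **Dietlein and Elgart [DE]** prove Poisson statistics and simplicity in case (C), at localized energies below an explicit threshold near the bottom of the spectrum. Their Poisson theorem requires the covering condition $\inf U>0$ and a Lipschitz density bounded below. An earlier continuum Minami estimate [CGK], which also assumes covering, was the subject of an erratum.
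* **Herschenfeld and Hislop [HH]** adapt [DE] to the polymer model near the band edges. They list as open problems the extension to the entire localization region and the removal of the covering condition.
* **Naboko, Nichols and Stolz [NNS]** prove simplicity of all eigenvalues of the polymer model for $m\times1\times\dots\times1$ tiles and for $2\times2$ tiles. They leave general tiles and the continuum open. Mallick [Ma] gives multiplicity bounds for further rectangular tiles.

Theorem 1 solves the two problems quoted from [HH]. It shows that the Lévy measures of [HK] are concentrated at $1$ for the polymer and continuum models. Theorem 2 settles the continuum problem of [NNS] and the polymer model with arbitrary rectangular tiles. For these models it rules out the degeneracy suspected in [HK].

We do not treat periodic background potentials or magnetic fields. Unlike the low-energy estimate of [DE], Theorem 3 gives no rate.

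### 1.4 Method and quoted tools

The core of the paper is Theorem 10: at a fixed energy, the Birman–Schwinger operator $v(H_\omega-z)^{-1}v$ almost surely has no multiple semisimple nonzero eigenvalue. A degeneracy of positive probability would survive analytic continuation in the couplings. By passing through absorbing couplings, we replace the distant random medium by free space. The degeneracy then produces a nonzero outgoing solution $f$ with $\int u_jf^2=0$ for all $j$. Its behaviour at infinity rules this out.

The reduction of simplicity to Birman–Schwinger operators is from [NNS], following [Si]. The fact that each $u_j$ acts as a scalar on an eigenspace that does not split is also used in [DE]. The final decomposition into independent cubes follows [Mo, Mi].

We quote the following results.

**(T1) Spectral averaging** [CH, Corollary 4.2]. For self-adjoint $A$, a unit vector $\varphi$ and a Borel set $I$,
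$$\int\langle v\varphi,1_I(A+tu)v\varphi\rangle\rho(t)\,dt\le C_\rho|I|.$$

**(T2) Logvinenko–Sereda inequality** [Ko]. Suppose that $S\subset\mathbb R^d$ meets every unit cell in measure at least $s>0$, and that $\hat\psi$ is supported in a ball of radius $a$. Then $\|\psi\|\le C(d,s,a)\|1_S\psi\|$.

**(T3) Ney–Spitzer theorem** [NS]. Let $\mathcal G$ be the Green function of an irreducible finite-range random walk on $\mathbb Z^d$ with mean $m\ne0$. If $|x_n|\to\infty$ and $x_n/|x_n|\to m/|m|$, then $\mathcal G(x_n-y)/\mathcal G(x_n)\to1$ for each $y$. For nearest-neighbour walks in $d=1$ this is elementary.

**(T4) Boundary values.** A trace-class-valued Herglotz function has nontangential limits in norm almost everywhere [Na]. A holomorphic function on a Jordan domain with rectifiable boundary vanishes if it has nontangential limit zero on a set of positive length (Luzin–Privalov, see [Go, Chapter X]).

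We also use standard elliptic estimates and weak unique continuation. In particular, if $\psi$ solves an eigenvalue equation on a fixed neighbourhood $S$ of the region where a cutoff $\vartheta$ varies, then
$$\|[\Delta,\vartheta]\psi\|\le C\|1_S\psi\|.\tag{1}$$
Cutoffs take values in $[0,1]$ and have uniformly bounded first and second derivatives. In case (D) all Sobolev spaces mean $\ell^2$. The probability space is taken complete.

## 2. Preliminary estimates

For $\zeta\in\ell^\infty(\mathbb Z^d;\mathbb C)$ and $\operatorname{Im}z\ge0$, put
$$V_\zeta=\sum_j\zeta_ju_j,\qquad T_\zeta=-\Delta+V_\zeta-z,\qquad\gamma_\zeta=-\operatorname{Im}V_\zeta .$$
If $\gamma_\zeta\ge0$, taking imaginary parts gives
$$\|\gamma_\zeta^{1/2}\psi\|^2\le|\langle\psi,T_\zeta\psi\rangle|.\tag{2}$$

**Lemma 4.** *Let $\zeta$ and $z$ range over bounded sets. For $\psi$ in the domain of the Laplacian on $\mathbb X$, or of its restriction to any cube,*
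$$\|\psi\|_{H^1}\le C\big(\|U^{1/2}\psi\|+\|T_\zeta\psi\|\big).\tag{3}$$

*Proof.* In case (D) this is trivial. In case (C), choose $c>0$ such that the periodic set $S=\{U\ge c\}$ has positive measure. Split $\psi$ in Fourier space at $|\xi|^2=|z|+1$. The high-frequency part has norm at most $\|(\Delta+z)\psi\|$. Applying (T2) to the other part gives
$$\|\psi\|\le C\big(\|1_S\psi\|+\|(\Delta+z)\psi\|\big).$$

On a cube, extend $\psi$ periodically by odd reflections, and reflect $S\cap\Lambda$ in the same way. The reflected set has the same measure in each unit cell as $S$. Apply the last inequality to the extension multiplied by $\vartheta(\cdot/n)$, where $0\ne\vartheta\in C_c^\infty$. Divide by $n^{d/2}$ and let $n\to\infty$. This gives the inequality on the cube, with a constant independent of the cube.

Finally, use $\|V_\zeta\psi\|\le C\|U^{1/2}\psi\|$ and $\|\nabla\psi\|^2\le\|\psi\|\|\Delta\psi\|$. ∎

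**Lemma 5.** *If $\sup_j\operatorname{Im}\zeta_j<0$, then $T_\zeta$ is boundedly invertible, and $\|\chi_xT_\zeta^{-1}v\|\le Ce^{-c|x|}$ with $C,c>0$ depending on $\zeta$ and $z$.*

*Proof.* By (2), $\|U^{1/2}\psi\|^2\le C\|\psi\|\|T_\zeta\psi\|$. Together with (3) this gives $\|\psi\|\le C\|T_\zeta\psi\|$. The adjoint is the complex conjugate of $T_\zeta$ and obeys the same bound, so $T_\zeta$ is invertible. The decay follows by the Combes–Thomas argument: conjugation by a smooth exponential weight of small rate $c$ changes $T_\zeta:H^2\to L^2$ by $O(c)$. ∎

The next lemma is a local form of the Wegner estimate of [CH, CHK].

**Lemma 6.** *Fix $E\in\mathbb R$. There is a finite-rank orthogonal projection $\Pi$, with translates $\Pi_j$, with the following property. For any cube $\Lambda$ and interval $I\subset[E-1,E+1]$, the variables $Y_j=\operatorname{tr}\big(\Pi_jv_j1_I(H_\Lambda)v_j\big)\geq0$ satisfy*
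$$\operatorname{tr}\big(\chi_x1_I(H_\Lambda)\big)\le C\sum_je^{-c|j-x|}Y_j,\qquad \mathbb E[1_{\mathcal B}Y_j]\le C|I|\,\mathbb P(\mathcal B)\tag{4}$$
*for every event $\mathcal B$ that does not depend on $\omega_j$. In particular, with $G_\Lambda=(H_\Lambda-E)^{-1}$ and $t\ge1$,*
$$\mathbb E\operatorname{tr}\big(\chi_x1_I(H_\Lambda)\big)\le C|I|,\qquad\mathbb P(\|G_\Lambda\|>t)\le C|\Lambda|/t.\tag{5}$$

*Proof.* The second inequality in (4) is (T1), and (5) follows from (4). In case (D), let $\Pi$ project onto $\ell^2(\operatorname{supp}u)$ and use $U=1$.

In case (C), let $\psi$ be an eigenfunction of $H_\Lambda$ with eigenvalue $\lambda\in I$, extended by zero. Put $w(y)=\exp(-c\sqrt{1+|y-x|^2})$. Then $\|(H_\Lambda-\lambda)w\psi\|\le Cc\|w\psi\|_{H^1}$. For small fixed $c$, (3) therefore gives
$$\|w\psi\|_{H^1}^2\le C\sum_jw(j)^2\|v_j\psi\|^2 .$$
Multiplication by $v$ is compact from $H^1(B_{r_0})$ to $L^2$. So for any $\delta>0$ we can choose $\Pi$ with
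$$\|v_j\psi\|^2\le\|\Pi_jv_j\psi\|^2+\delta\|\psi\|^2_{H^1(j+B_{r_0})}.$$
Since $\sum_jw(j)^2\|\psi\|^2_{H^1(j+B_{r_0})}\le C\|w\psi\|_{H^1}^2$, the last term can be absorbed when $\delta$ is small. Hence $\|\chi_x\psi\|^2\le C\sum_jw(j)^2\|\Pi_jv_j\psi\|^2$. Sum over an orthonormal basis of such eigenfunctions. ∎

Call $z$, with $\operatorname{Im}z\ge0$, **admissible** if there is $q$ such that for almost every $\omega$:

* $T_\omega$ is injective and its range contains all compactly supported $L^2$ functions;
* with $G=T_\omega^{-1}$, each $G1_{B_n}$ is compact, depends measurably on $\omega$, and satisfies $\|G1_{B_n}\|\le C_\omega n^q$.

Every $z$ with $\operatorname{Im}z>0$ is admissible. Let $\mathcal Q_n$ be the set of cubes $\Lambda$ with $B_{6n}\subset\Lambda\subset B_{n^3}$. We extend $G_\Lambda$ by zero outside $\Lambda$.

**Lemma 7.** *If (Loc) holds at $E$, then $z=E$ is admissible, and almost surely*
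$$\max_{\Lambda\in\mathcal Q_n}\|G_\Lambda v-Gv\|\to0 .$$

*Proof.* By (T1), almost surely $v_j1_{\{E\}}(H_\omega)=0$ for every $j$. An element of $\ker T_\omega$ then solves $-\Delta\psi=E\psi$ in $L^2$, so it is zero.

For large $n$, choose a scale $\ell\in[n^{1/2},n]$ from (Loc). Put $q=6d+5$ and take $p$ large. Note that $\#\mathcal Q_n\le Cn^{3d+3}$. By (5), (Loc) and the Borel–Cantelli lemma, the following hold almost surely for all large $n$:

* $\|G_\Lambda\|\le n^q$ for all $\Lambda\in\mathcal Q_n$;
* the estimate in (Loc) holds in $x+B_\ell$ for all $x\in B_{5n}\cap\mathbb Z^d$.

Let $h$ be a unit vector supported in $B_n$, let $\Lambda\in\mathcal Q_n$, and put $\psi=G_\Lambda h$. For $x$ within bounded distance of $\partial B_{3n}$, the function $\psi$ solves the homogeneous equation in $x+B_\ell$. Thus $\|\chi_x\psi\|\le n^{q-p/2}$.

Take $\vartheta=1$ on $B_{3n}$ and $\vartheta=0$ outside $B_{3n+1}$. By (1), for every $\Lambda'\in\mathcal Q_n$,
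$$\|(H_{\Lambda'}-E)\vartheta\psi-h\|\le Cn^{d+q-p/2},\qquad\text{so}\qquad\|\vartheta\psi-G_{\Lambda'}h\|\le Cn^{d+2q-p/2}.$$
This includes $\Lambda'=\Lambda$. Therefore $\|(G_\Lambda-G_{\Lambda'})1_{B_n}\|\le n^{-2}$ for all $\Lambda,\Lambda'\in\mathcal Q_n$.

It follows that the compact operators $G_{B_{6m}}1_{B_n}$ converge in norm as $m\to\infty$. The limit is within $C/n$ of $G_\Lambda1_{B_n}$ for each $\Lambda\in\mathcal Q_n$. Applied to $h$, it gives an $L^2$ solution of $T_\omega\psi=h$, which then lies in $H^2$. So the limit is $G1_{B_n}$, and all the claims follow. ∎

## 3. Two rigidity lemmas

The hypotheses in this section involve $f^2$, not $|f|^2$.

For $d\ge2$ and $k\ne0$ with $0\le\arg k\le\pi/2$, let
$$\Gamma_k(x)=\tfrac i4\Big(\frac k{2\pi|x|}\Big)^{d/2-1}H^{(1)}_{d/2-1}(k|x|)$$
be the outgoing fundamental solution of $-\Delta-k^2$. Let $\Gamma_0$ be the Newtonian kernel, which is logarithmic if $d=2$. Write $\hat g(\xi)=\int e^{-i\xi\cdot y}g(y)\,dy$.

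**Lemma 8.** *In case (C) with $d\ge2$, let $g\in L^2$ have compact support. Let $f=\Gamma_k*g+c_0$, where the constant $c_0$ is zero unless $k=0$. If $\int u_jf^2=0$ for all $j$, then $f$ has compact support.*

*Proof.* Write $x=r\theta$ with $|\theta|=1$. Every $\theta$ is a limit of directions $j/|j|$ with $j\in\mathbb Z^d$ and $|j|\to\infty$.

First let $k=0$, and suppose that $f$ does not vanish near infinity. The multipole expansion gives $f(x)=h(r)(Y(\theta)+o(1))$, where $h(r)$ is $\log r$ or a power of $r$, and $Y\ne0$ is a spherical harmonic. Divide $\int u_jf^2=0$ by $h(|j|)^2$ and pass to the limit. This gives $Y^2\int u\equiv0$, a contradiction.

Now let $k\ne0$. Denote by $O_*(r^{-p})$ a function that is smooth for large $r$ and whose derivatives of each order $m\geq0$ are $O(r^{-p-m})$. The Hankel asymptotics, together with $|x-y|=r-\theta\cdot y+O_*(r^{-1})$ for bounded $y$, give
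$$f(x)=e^{ikr}\Big(c_k\,\hat g(k\theta)\,r^{-(d-1)/2}+O_*(r^{-(d+1)/2})\Big),\qquad c_k\ne0.\tag{6}$$
We recall Rellich's lemma:
$$\hat g(k\theta)=0\ \text{ for all }\theta\quad\Longrightarrow\quad\Gamma_k*g\text{ has compact support}.\tag{7}$$
To see this, note that outside a ball containing $\operatorname{supp}g$, each spherical harmonic coefficient has the form $r^{1-d/2}(\alpha H^{(1)}_\nu(kr)+\beta H^{(2)}_\nu(kr))$. By (6) it is $o(|e^{ikr}|r^{-(d-1)/2})$, which forces $\alpha=\beta=0$.

Put $P=-\Delta-4k^2$. If $\hat u(2k\theta)\equiv0$, then (7), applied with $2k$, shows that $u=Pw$ for a compactly supported $w\in L^2$. Repeat this as long as possible. The process stops, because the nonzero entire function $\hat u$ vanishes only to finite order at $2ke_1$. Thus
$$u=P^nw,\qquad n\geq0,\quad w\in L^2\text{ compactly supported},\quad\hat w(2k\theta)\not\equiv0 .$$

For smooth $a$, direct differentiation gives
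$$P\Big[e^{2ikr}\big(a(\theta)r^{-p}+O_*(r^{-p-1})\big)\Big]=e^{2ikr}\Big(2ik(2p-d+1)\,a(\theta)r^{-p-1}+O_*(r^{-p-2})\Big).$$
The factor $2p-d+1$ is nonzero for $p\ge d-1$. Hence (6) implies
$$P^n(f^2)=e^{2ikr}r^{-(d-1)-n}\big(c\,\hat g(k\theta)^2+O(r^{-1})\big),\qquad c\ne0 .$$

For large $j$ we have $0=\int u_jf^2=\int w(y)\,P^n(f^2)(j+y)\,dy$. Divide by $e^{2ik|j|}|j|^{-(d-1)-n}$ and let $j/|j|\to\theta$. The result is
$$\hat g(k\theta)^2\,\hat w(-2k\theta)=0\qquad\text{for all }\theta .$$
Both factors are real analytic on the connected sphere, and the second is not identically zero. So $\hat g(k\theta)\equiv0$, and (7) applies. ∎

**Lemma 9.** *In case (D), let $f\in\ell^2$, and suppose that $g=(-\Delta+1)f$ has finite support. If $\sum_xu_j(x)f(x)^2=0$ for all $j$, then $f$ has finite support.*

*Proof.* Rescale so that $\mathbb X=\mathbb Z^d$. The index $j$ now runs over a sublattice of finite index. We have $f=\Gamma*g$, where $\Gamma$ is the kernel of $(-\Delta+1)^{-1}$.

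Let $\xi\in\mathbb R^d$ satisfy $\sum_l2\cosh\xi_l=2d+1$. The walk with steps $\pm e_l$ of probabilities $e^{\pm\xi_l}/(2d+1)$ has nonzero mean. Its Green function is $(2d+1)e^{\xi\cdot x}\Gamma(x)$. Let $j\to\infty$ in the direction of the mean. By (T3),
$$\frac{f(j+x)}{\Gamma(j)}\to e^{-\xi\cdot x}\sum_yg(y)e^{\xi\cdot y}.$$
Since $\sum_xu(x)e^{-2\xi\cdot x}>0$, the hypothesis gives $\sum_yg(y)e^{\xi\cdot y}=0$.

Thus the Laurent polynomial $\tilde g(s)=\sum_yg(y)s^y$ vanishes at all zeros in $(0,\infty)^d$ of
$$p(s)=2d+1-\sum_l(s_l+s_l^{-1}).$$
For large $m$, divide $s_1^m\tilde g$ by $-s_1p$, which is a monic quadratic in $s_1$. The remainder is $\alpha(s')s_1+\beta(s')$, where $\alpha,\beta$ are Laurent polynomials in $s'=(s_2,\dots,s_d)$. For real $s'$ near $(1,\dots,1)$, the quadratic has two distinct positive roots. Hence $\alpha=\beta=0$.

So $p$ divides $\tilde g$. This means that $g=(-\Delta+1)h$ with $h$ finitely supported, and then $f=h$. ∎

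## 4. Simplicity of the Birman–Schwinger operator

Let $\mathcal M$ be the set of compact operators that have a nonzero semisimple eigenvalue of multiplicity at least two.

**Theorem 10.** *If $z$ is admissible, then almost surely $K_\omega:=vT_\omega^{-1}v\notin\mathcal M$.*

We first describe $\mathcal M$ by analytic equations. Let $D$ be a closed disc with rational centre and radius such that $0\notin D$. Let $\mathcal U_D$ be the open set of compact operators $K$ that have no spectrum on $\partial D$ and whose Riesz projection $P_K$ for $D$ has rank at least two. The map
$$\Phi_D(K)=\Big(K-\frac{\operatorname{tr}KP_K}{\operatorname{tr}P_K}\Big)P_K$$
is holomorphic on $\mathcal U_D$. If $\mathcal M_D$ denotes its zero set, then $\mathcal M=\bigcup_D\mathcal M_D$.

Whenever $T_\zeta$ is injective and $T_\zeta X_\zeta=v$ for a bounded operator $X_\zeta$, put $K_\zeta=vX_\zeta$. Both $T_\zeta$ and $K_\zeta$ are symmetric for the *bilinear* form $(f,g)=\int fg$. Consequently
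$$(\phi',(K_\zeta-K_{\zeta'})\phi)=(X_{\zeta'}\phi',(V_{\zeta'}-V_\zeta)X_\zeta\phi).\tag{8}$$
If $K_\zeta\phi=\mu\phi$ with $\mu\ne0$, then $f=X_\zeta\phi$ satisfies
$$vf=\mu\phi,\qquad(T_\zeta-\mu^{-1}u)f=0.\tag{9}$$

*Proof of Theorem 10.* In case (C) with $d=1$, two $H^2$ solutions of the differential equation in (9) have zero Wronskian, so the theorem is immediate. We exclude that case from now on.

Suppose that the theorem fails. Then for some $D$, the set $\mathcal A$ of $\omega$ that satisfy the admissibility conditions and $K_\omega\in\mathcal M_D$ has positive probability. By Fubini's theorem and the Lebesgue density theorem, we can fix $\omega\in\mathcal A$ with the following property:

$(*)$ For each finite $J\subset\mathbb Z^d$, the section $\{\omega'_J:(\omega'_J,\omega_{J^c})\in\mathcal A\}$ meets every neighbourhood of $\omega_J$ in positive Lebesgue measure.

**Step 1. An estimate for absorbing perturbations.** Suppose that $\zeta\in\ell^\infty$ satisfies, for some $\kappa>0$,
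$$|\zeta_j-\omega_j|\le-\kappa\operatorname{Im}\zeta_j\qquad\text{for all }j.\tag{10}$$
Put $W=V_\zeta-V_\omega$ and $\gamma=\gamma_\zeta$, so that $|W|\le\kappa\gamma$. If $T_\zeta\psi=0$, then (2) gives $W\psi=0$, so $T_\omega\psi=0$ and $\psi=0$. Thus $T_\zeta$ is injective.

Assume that $X_\zeta$ exists. Then $\psi=(X_\zeta-X_\omega)\phi$ solves $T_\zeta\psi=-WX_\omega\phi$, and (2) gives $\|\gamma^{1/2}\psi\|\le\kappa\|\gamma^{1/2}X_\omega\phi\|$. Together with (8), this yields
$$\|\gamma^{1/2}X_\zeta\|\le(1+\kappa)\|\gamma^{1/2}X_\omega\|,\qquad\|K_\zeta-K_\omega\|\le\kappa(1+\kappa)\|\gamma^{1/2}X_\omega\|^2.\tag{11}$$

Next consider any $\zeta$ that agrees with $\omega$ outside a finite set $J$. Let $B$ be a cube containing the supports of $u$ and of all $u_j$ with $j\in J$. The operator $WG1_B$ is compact on $L^2(B)$, and $T_\zeta Gh=(1+WG1_B)h$ there. So if $T_\zeta$ is injective, then $1+WG1_B$ is invertible and
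$$X_\zeta=G(1+WG1_B)^{-1}v.$$
The right side is holomorphic on the open set of $\zeta_J\in\mathbb C^J$ where the inverse exists. That set contains $\omega_J$ and all points satisfying (10). By $(*)$, the holomorphic function $\Phi_D(K_\zeta)$ vanishes on a complex neighbourhood of $\omega_J$.

**Step 2. The degeneracy persists on an open subset of $\ell^\infty$.** Put $a_*=-i$ in case (C), and $a_*=\operatorname{Re}z+1-i$ in case (D). For $0<\sigma<1$ and $R>r_0$, define
$$\zeta^*_j=\omega_j-i\sigma\quad(j\in B_R),\qquad\zeta_j^*=a_*\quad(j\notin B_R).$$
Let $\|\zeta-\zeta^*\|_\infty<\sigma/2$, and set
$$\zeta^{n,s}=\omega+s1_{B_n}(\zeta-\omega),\qquad0\le s\le1 .$$
The configuration $\zeta$ and all the $\zeta^{n,s}$ satisfy (10), with $\kappa$ independent of $\sigma,R,n,s$. For each of them,
$$\gamma\le C\big(\sigma+1_{B_{R-r_0}^c}\big).$$
The operators $X_\zeta$ and $X_{\zeta^{n,s}}$ exist, by Lemma 5 and Step 1.

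Since $X_\omega$ is compact, $\|1_{B_{R-r_0}^c}X_\omega\|\to0$ as $R\to\infty$. By (11), we may therefore fix $\sigma$ small and $R$ large so that $K_\zeta$ and all $K_{\zeta^{n,s}}$ lie in $\mathcal U_D$. From now on, constants may depend on $\omega,\sigma,R$.

The function $s\mapsto\Phi_D(K_{\zeta^{n,s}})$ is real analytic on $[0,1]$, and it vanishes for small $s$ by Step 1. Hence $\Phi_D(K_{\zeta^{n,1}})=0$.

Put $W_n=V_{\zeta^{n,1}}-V_\omega$. Then $X_{\zeta^{n,1}}=G(v-W_nX_{\zeta^{n,1}})$, and (11) gives $\|W_nX_{\zeta^{n,1}}\|\le C$. By admissibility, $\|X_{\zeta^{n,1}}\|\le Cn^q$. Now (8) and Lemma 5 give
$$\|K_\zeta-K_{\zeta^{n,1}}\|\le C\,\|1_{B_{n-r_0}^c}X_\zeta\|\,\|X_{\zeta^{n,1}}\|\longrightarrow0 .$$
Therefore $\Phi_D(K_\zeta)=0$ whenever $\|\zeta-\zeta^*\|_\infty<\sigma/2$.

Let $\mathcal O$ be the connected component of $\zeta^*$ in the open set
$$\{\zeta\in\ell^\infty:\ T_\zeta\text{ is boundedly invertible and }K_\zeta\in\mathcal U_D\}.$$
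By the identity theorem, $\Phi_D(K_\zeta)=0$ throughout $\mathcal O$.

**Step 3. Null solutions.** Let $\zeta\in\mathcal O$. Then $K_\zeta$ has an eigenvalue $\mu\in D$ whose eigenspace has complex dimension at least two. Any quadratic form on that space has a nontrivial zero. So we can choose an eigenvector $\phi$ with $\|\phi\|=1$ and $(\phi,\phi)=0$.

Add a small number $t$ to $\zeta_j$, and call the resulting operator $K(t)$. Since $\Phi_D(K(t))=0$, the vector $\phi(t)=P_{K(t)}\phi$ satisfies $K(t)\phi(t)=\mu(t)\phi(t)$, with $\mu(t)$ analytic. Differentiate at $t=0$ and pair with $\phi$. By symmetry,
$$(\phi,K'(0)\phi)=\mu'(0)(\phi,\phi)=0 .$$
In view of (8), the function $f=X_\zeta\phi$ satisfies (9) and
$$\int u_jf^2=0\ \text{ for every }j,\qquad\|vf\|\ge\operatorname{dist}(0,D)>0.\tag{12}$$

**Step 4. The lattice case.** For $N>R$ and $0\le\eta\le1$, let $\zeta^\eta=\zeta^*$ on $B_N$, and let
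$$\zeta_j^\eta=z+1-i\eta(1+\operatorname{Im}z)\qquad(j\notin B_N).$$
Then $\zeta^1=\zeta^*$. Because $U=1$, we have $T_{\zeta^\eta}=-\Delta+\sum_j(\zeta^\eta_j-z)u_j$.

For $j\in B_R$, the coefficient $\zeta_j^\eta-z$ has imaginary part at most $-\sigma$. Every other coefficient has the form $1-i\tau$ with $\tau\ge0$. Hence $\operatorname{Re}\big((1+ia)T_{\zeta^\eta}\big)\ge1$ for some large $a$ independent of $N$ and $\eta$. So the inverses $T_{\zeta^\eta}^{-1}$ are uniformly bounded.

By (8) and the decay of $X_{\zeta^*}$, we get $\sup_\eta\|K_{\zeta^\eta}-K_{\zeta^*}\|\to0$ as $N\to\infty$. Thus $\zeta^0\in\mathcal O$ for large $N$.

Let $f$ be the function from Step 3 at $\zeta^0$. By (9), $(-\Delta+1)f$ has finite support, so by Lemma 9 the same is true of $f$. Take a point $x$ of its support with maximal first coordinate. Equation (9) at the next site in the first coordinate direction gives $f(x)=0$. This contradiction proves the theorem in case (D).

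**Step 5. The continuum case: uniform bounds.** For $N>R$ and $0<\eta\le1$, let $\zeta^\eta=\zeta^*$ on $B_N$, and let $\zeta_j^\eta=-i\eta$ elsewhere. Again $\zeta^1=\zeta^*$, and $T_{\zeta^\eta}$ is invertible by Lemma 5. We claim that
$$\|\chi_xX_{\zeta^\eta}\|\le CN^d(1+|x|).\tag{13}$$
In this step all constants are independent of $N$, $\eta$ and $x$.

Let $\|\phi\|=1$, $\psi=X_{\zeta^\eta}\phi$ and $\gamma=\gamma_{\zeta^\eta}$. The function $\gamma$ is uniformly bounded, and
$$|V_{\zeta^\eta}|+u+\eta U\le C\gamma .$$
So (2) gives $\|\gamma^{1/2}\psi\|^2\le\|v\psi\|\le C\|\gamma^{1/2}\psi\|$. Using the equation and (3), we obtain
$$\|\gamma^{1/2}\psi\|+\|v\psi\|+\|(\Delta+z)\psi\|\le C,\qquad\|\psi\|\le C\eta^{-1/2}.\tag{14}$$
If $z\notin[0,\infty)$, this gives $\|\psi\|\le C$, and (13) follows.

Now let $z=E\ge0$, and put $\mathcal R_\eta=(-\Delta-E-i\eta)^{-1}$. Then
$$\psi=\mathcal R_\eta g_\eta+i\eta\,\mathcal R_\eta(U-1)\psi,\qquad g_\eta=v\phi-(V_{\zeta^\eta}+i\eta U)\psi.\tag{15}$$
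Here $g_\eta$ is supported in $B_{N+r_0}$, and $\|g_\eta\|\le C$. We use the two free resolvent bounds
$$\|\chi_x\nabla\mathcal R_\eta\chi_y\|\le C,\qquad\|\chi_x\nabla\mathcal R_\eta\|\le C\eta^{-1/2}.$$
The first holds because $|\nabla\Gamma_k(x)|\le C(1+|x|^{1-d})$ for bounded $k$. For the second, split the multiplier $\xi/(|\xi|^2-E-i\eta)$ at $|\xi|^2=E+1$. The outer part is uniformly bounded. The inner part has $L^2$ norm $O(\eta^{-1/2})$, which gives a Hilbert–Schmidt bound after multiplication by $\chi_x$.

By (14) and (15), $\|\chi_x\nabla\psi\|\le CN^d$ for all $x$. Since $\|v\psi\|\le C$ and $v\ne0$, the Poincaré inequality on $B_{r_0}$ gives $\|1_{B_{r_0}}\psi\|\le CN^d$. The Poincaré inequality along a chain of adjacent cells then gives (13).

Combining (8), (13) and Lemma 5, we find
$$\sup_\eta\|K_{\zeta^\eta}-K_{\zeta^*}\|\le C\sum_{x\notin B_{N-r_0}}e^{-c|x|}N^d(1+|x|)\longrightarrow0\qquad(N\to\infty).$$
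Fix $N$ so large that $\zeta^\eta\in\mathcal O$ for all $\eta\in(0,1]$.

**Step 6. The continuum case: removing the absorption.** Let $f_\eta$ and $\mu_\eta$ be given by Step 3 at $\zeta^\eta$. By (13) and (14), the $f_\eta$ are bounded in $H^2_{\rm loc}$. Along a sequence $\eta\to0$, we have $\mu_\eta\to\mu\in D$ and $f_\eta\to f$ in $L^2_{\rm loc}$, with $f\in H^2_{\rm loc}$. The limit satisfies (12) and
$$(-\Delta-z)f=g,\qquad g=\Big(\mu^{-1}u-\sum_{j\in B_N}\zeta_j^*u_j\Big)f.\tag{16}$$

It suffices to show that $f$ has the form required in Lemma 8, with $k=\sqrt z$. For then $f$ has compact support, so $f=0$ by unique continuation for (16). This contradicts (12).

If $z\notin[0,\infty)$, then $f\in L^2$, and hence $f=\Gamma_k*g$.

Let $z=E\ge0$, and use (15) with $\psi=f_\eta$. We have $g_\eta\to g$ in $L^2$ with fixed compact support. Also $\nabla\Gamma_{\sqrt{E+i\eta}}\to\nabla\Gamma_k$ in $L^1_{\rm loc}$. We will show that
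$$\eta\,\nabla\mathcal R_\eta(U-1)f_\eta\to0\quad\text{in distributions}.\tag{17}$$
It then follows that $\nabla f=\nabla\Gamma_k*g$, so $f=\Gamma_k*g+c_0$. Equation (16) gives $Ec_0=0$, as required.

To prove (17), fix $\varphi\in C_c^\infty$ and a coordinate $l$. Put
$$w_\eta=\eta^{1/2}\mathcal R_\eta\partial_l\varphi,\qquad h_\eta=\eta^{1/2}f_\eta .$$
We must show that $(w_\eta,(U-1)h_\eta)\to0$. By (14),
$$\|h_\eta\|\le C,\qquad\|(\Delta+E)h_\eta\|\le C\eta^{1/2}.$$
Moreover,
$$|\hat w_\eta(\xi)|^2=\frac{\eta\,\xi_l^2\,|\hat\varphi(\xi)|^2}{(|\xi|^2-E)^2+\eta^2}.$$
So $w_\eta$ is bounded in every Sobolev space, and the measures $|\hat w_\eta|^2d\xi$ converge weakly to a finite measure $\nu$. If $E>0$, then $\nu$ is absolutely continuous with respect to surface measure on $\{|\xi|^2=E\}$. If $E=0$, then $\nu=0$.

For periodic $F$, the Sobolev inequality on each cell gives $\|Fw_\eta\|\le C\|F\|_{L^2([0,1)^d)}$. Since $U-1$ is periodic with mean zero, it therefore suffices to replace $U-1$ by $e^{2\pi in\cdot x}$ with $n\in\mathbb Z^d\setminus\{0\}$.

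Let $S_\tau=\{\xi:||\xi|^2-E|\le\tau\}$. For $\tau>0$ we have $\|\hat h_\eta\|_{L^2(S_\tau^c)}\to0$. Plancherel's theorem and the Cauchy–Schwarz inequality give
$$\limsup_{\eta\to0}|(w_\eta,e^{2\pi in\cdot x}h_\eta)|\le C\,\nu(S_\tau-2\pi n)^{1/2}.$$
As $\tau\downarrow0$, the right side tends to $C\nu(S_0-2\pi n)^{1/2}$. This is zero, because in dimension $d\ge2$ two distinct spheres meet in a set of surface measure zero. This proves (17) and completes the proof. ∎

## 5. Proof of Theorem 2

Write $K(z)=v(H_\omega-z)^{-1}v$. By Theorem 10, almost surely $K(z)\notin\mathcal M$ for all $z\in\mathbb Q+i\mathbb Q$ with $\operatorname{Im}z>0$. Fix such an $\omega$.

For a bounded interval $I$, the operator $v1_I(H_\omega)$ is Hilbert–Schmidt, and $v1_{I^c}(H_\omega)(H_\omega-z)^{-1}v$ is analytic across the interior of $I$. So by (T4), $K$ has a nontangential norm limit $K(E)$ for almost every real $E$.

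**We claim that $K(E)\notin\mathcal M$ for almost every $E$.** Suppose not. By countability there are a disc $D$, a number $h>0$, and a set $A$ of positive outer measure and diameter less than $h$, such that for every $E\in A$,
$$K(E)\in\mathcal M_D,\qquad K(x+iy)\in\mathcal U_D\ \text{ whenever }\ |x-E|<y<h .$$
The union of these triangles is $\{x+iy:\operatorname{dist}(x,A)<y<h\}$. It is a Jordan domain with rectifiable boundary, and the boundary has a horizontal tangent at almost every point of $A$.

On this domain $\Phi_D(K(z))$ is holomorphic, with nontangential limit zero at those points. Applying (T4) to its matrix elements shows that it vanishes identically. This contradicts the choice of $\omega$ and proves the claim.

The next step follows [NNS, Section 2]. Let
$$Z=\{E\in\mathbb R:\ \dim\ker(H_\omega+tu-E)\ge2\text{ for some }t\in\mathbb R\}.$$
Suppose that $E\in Z$ is not an eigenvalue of $H_\omega$ and that $K(E)$ exists. Then $t\ne0$, and $v$ is injective on the kernel in question. For $\psi$ in that kernel,
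$$v\psi=-tK(E+i\eta)v\psi-i\eta\,v(H_\omega-E-i\eta)^{-1}\psi .$$
The last term tends to zero as $\eta\downarrow0$. So $-1/t$ is a multiple eigenvalue of $K(E)$. It is semisimple, because $\operatorname{Im}K(E)\ge0$ gives $\|(K(E)+t^{-1}+is)^{-1}\|\le1/s$ for $s>0$. Thus $K(E)\in\mathcal M$. By the claim, $Z$ is Lebesgue null.

The set $Z$ does not depend on $\omega_0$. Condition on the other couplings and apply (T1) to a Borel null set containing $Z$. We find that, almost surely, every eigenfunction $\psi$ belonging to a multiple eigenvalue of $H_\omega$ satisfies $v\psi=0$. By translation invariance, it satisfies $v_j\psi=0$ for all $j$. It is then an $L^2$ eigenfunction of $-\Delta$, which is impossible. ∎

## 6. Proof of Theorem 3

Let $I=[E-\varepsilon,E+\varepsilon]$. Let $\mathcal B_j$ be the event that, for some value of the $j$-th coupling in $[-b,b]$, the operator on $Q$ has at least two eigenvalues in $I$. This event contains $\{n_Q\ge2\}$ and does not depend on $\omega_j$. By (4),
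$$\mathbb E\big[n_Q1_{\{n_Q\ge2\}}\big]\le C\varepsilon\sum_{j:\,v_j1_Q\ne0}\mathbb P(\mathcal B_j).$$

Let $M$ be the side of $Q$, and put $n=\lfloor\sqrt M\rfloor$. All but $o(|Q|)$ indices in the sum satisfy $Q-j\in\mathcal Q_n$. By translation invariance, it suffices to prove that $\mathbb P(\mathcal B_0)\to0$ uniformly over cubes $Q\in\mathcal Q_n$ of side $M$.

For a bounded operator $A$, put $s(A)=\inf_{\dim F=2}\|A|_F\|$, where $F$ ranges over subspaces. This function is $1$-Lipschitz in norm. By Lemma 7, $K_\omega=vGv$ is compact and self-adjoint. By Theorem 10, its nonzero eigenvalues are almost surely simple.

So for each real $t$, the Fredholm operator $1+tK_\omega$ is bounded below on a subspace of codimension at most one. Hence $s(1+tK_\omega)>0$, and by continuity
$$\beta(\omega):=\min_{|t|\le2b}s(1+tK_\omega)>0\quad\text{almost surely}.$$

By (5), $\varepsilon\|G_Q\|\le1/2$ outside an event of probability at most $C\varepsilon|Q|$. Suppose that this bound and $\mathcal B_0$ both hold. Then there are $|t|\le2b$ and a two-dimensional space of functions $\psi$ for which $e=(H_Q+tu-E)\psi$ satisfies $\|e\|\le\varepsilon\|\psi\|$. From $\psi=G_Qe-tG_Qu\psi$ we get
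$$\|\psi\|\le4b\|G_Qv\|\,\|v\psi\|,\qquad(1+t\,vG_Qv)v\psi=vG_Qe .$$
Thus $v$ is injective on this space, and $s(1+t\,vG_Qv)\le4b\varepsilon\|G_Qv\|^2$.

Put $\delta_n=\max_{\Lambda\in\mathcal Q_n}\|G_\Lambda v-Gv\|$. We have shown that
$$\mathbb P(\mathcal B_0)\le C\varepsilon|Q|+\mathbb P\Big(\beta\le C\delta_n+4b\varepsilon(\|Gv\|+\delta_n)^2\Big).$$
Almost surely $\beta>0$, $\|Gv\|<\infty$ and $\delta_n\to0$. So the right side tends to zero. ∎

## 7. Proof of Theorem 1

Let $\phi\ge0$ be Lipschitz and supported in $[-a,a]$. Put
$$\varepsilon=L^{-d},\qquad\phi_\varepsilon(\lambda)=\phi\Big(\frac{\lambda-E}\varepsilon\Big),\qquad I=[E-a\varepsilon,E+a\varepsilon],\qquad M=\lfloor\sqrt L\rfloor .$$
In a cube $\Lambda$ of side $L'\ge L$, place $\lfloor L'/(M+2r_0)\rfloor^d$ cubes $Q$ of side $M$ on a grid of spacing $M+2r_0$. Up to translation, the operators $H_Q$ are i.i.d. The cubes cover all but a fraction $O(L^{-1/2})$ of $\Lambda$.

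**Lemma 11.** *As $L\to\infty$, uniformly in $L'\ge L$,*
$$\mathbb E\Big|\operatorname{tr}\phi_\varepsilon(H_\Lambda)-\sum_Q\operatorname{tr}\phi_\varepsilon(H_Q)\Big|=o(\varepsilon|\Lambda|).$$

*Proof.* Distances are taken in the maximum norm. Choose a scale $\ell\in[L^{1/16},L^{1/8}]$ from (Loc), and put $p=16d$.

Call $x\in\mathbb Z^d$ *good* if the estimate in (Loc) holds in $B=x+B_\ell$ and $\|G_B\|\le\varepsilon^{-1}\ell^{-d}$. Call $Q$ *good* if all $x\in Q\cap\mathbb Z^d$ within distance $5\ell^2$ of $\partial Q$ are good. By (5),
$$\mathbb P(Q\text{ is not good})\le M^d(\ell^{-p}+C\ell^{2d}\varepsilon)\le CL^{-d/4}.$$

Suppose that $x$ is good and that $(H_\omega-\lambda)\psi=0$ in $B$, with $\lambda\in I$. Then $\psi-(\lambda-E)G_B\psi$ solves the equation at energy $E$ in the interior of $B$. Hence, for large $L$,
$$\|\chi_x\psi\|\le(\ell^{-p}+2a\ell^{-d})\|1_B\psi\|\le\tfrac12\max_{|y-x|\le\ell}\|\chi_y\psi\|.\tag{18}$$

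Let $\vartheta_Q$ be a cutoff supported in $Q$ that equals $0$ within distance $3\ell^2$ of $\partial Q$ and equals $1$ beyond distance $3\ell^2+1$. Put $\vartheta=\sum_{Q\text{ good}}\vartheta_Q$.

Let $A$ and $A'$ be the operators $H_\Lambda$ and $\bigoplus_QH_Q$, in either order. Let $\psi$ be a normalized eigenfunction of $A$ with eigenvalue $\lambda\in I$. If $Q$ is good and $x$ is within bounded distance of the region where $\vartheta_Q$ varies, we can iterate (18) $\ell$ times. This gives $\|\chi_x\psi\|\le2^{-\ell}\|1_Q\psi\|$. By (1),
$$\|(A'-\lambda)\vartheta\psi\|^2\le C\sum_QM^d4^{-\ell}\|1_Q\psi\|^2\le CM^d4^{-\ell}.$$
By the spectral theorem,
$$\|(\phi_\varepsilon(A')-\phi_\varepsilon(\lambda))\vartheta\psi\|\le\tau:=C\varepsilon^{-1}M^{d/2}2^{-\ell},$$
and $\tau\to0$. Summing over an orthonormal basis of such eigenfunctions, we get
$$\begin{aligned}\operatorname{tr}\phi_\varepsilon(A')&\ge\sum_\psi\langle\vartheta\psi,\phi_\varepsilon(A')\vartheta\psi\rangle\\&\ge\operatorname{tr}\phi_\varepsilon(A)-\|\phi\|_\infty\operatorname{tr}\big((1-\vartheta^2)1_I(A)\big)-\tau\operatorname{tr}1_I(A).\end{aligned}$$
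By (5), the last term has expectation $o(\varepsilon|\Lambda|)$. It remains to show the same for the middle term.

Call $x$ *deep* if it lies in some $Q$ at distance at least $8\ell^2$ from $\partial Q$. There are $o(|\Lambda|)$ cells that are not deep, and each contributes at most $C\varepsilon$, by (5).

On a deep cell, $1-\vartheta^2$ is the indicator of the event that $Q$ is not good. This event does not depend on $\omega_j$ for $|j-x|\le\ell^2$. By (4), such a cell contributes at most
$$C\varepsilon\big(L^{-d/4}+e^{-c\ell^2/2}\big)=o(\varepsilon).$$
Using both orders of $A$ and $A'$ proves the lemma. ∎

Divide the estimate of Lemma 11 by $|\Lambda|$ and let $L'\to\infty$. Together with (5), this gives
$$\mathbb E\operatorname{tr}\phi_\varepsilon(H_Q)=M^d\int\phi_\varepsilon\,d\mathcal N+o(\varepsilon M^d)=\varepsilon M^d\big(\nu_L(\phi)+o(1)\big).\tag{19}$$

Put $\tilde\phi=1-e^{-\phi}$. The variables $1-e^{-\operatorname{tr}\phi_\varepsilon(H_Q)}$ and $\operatorname{tr}\tilde\phi_\varepsilon(H_Q)$ agree when $H_Q$ has at most one eigenvalue in $I$. Otherwise they differ by at most $\operatorname{tr}1_I(H_Q)$. By Theorem 3, and by (19) applied to $\tilde\phi$,
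$$\alpha_L:=\mathbb E\big(1-e^{-\operatorname{tr}\phi_\varepsilon(H_Q)}\big)=\varepsilon M^d\big(\nu_L(\tilde\phi)+o(1)\big).$$

By (5), $\nu_L$ has density at most $C$ on $[-L^d,L^d]$. So $\nu_L(\tilde\phi)$ is bounded and $\alpha_L\to0$. Now take $L'=L$. The number $n_L$ of small cubes satisfies $n_L\varepsilon M^d\to1$. Lemma 11 and independence give
$$\mathbb E\,e^{-\xi_L(\phi)}=(1-\alpha_L)^{n_L}+o(1)=\exp\big(-\nu_L(1-e^{-\phi})\big)+o(1).$$

Tightness of $(\xi_L)$ follows from (5). Every sequence of the $\nu_L$ has a subsequence converging vaguely to a measure $\nu$ of bounded density. Along it, the Laplace functional of $\xi_L$ converges to that of the Poisson process of intensity $\nu$. Finally, if $\mathcal N'(E)$ exists, then $\nu_L\to\mathcal N'(E)\,ds$ along the full sequence. ∎
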